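# The sharp uniform convergence rate of the empirical Brenier map

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine how fast the optimal transport map onto an empirical measure converges uniformly. For positive Hölder densities on smooth convex domains, the rate up to the boundary is $(\log n/n)^{1/d}$ for $d\ge3$ and $\log n/\sqrt n$ for $d=2$. We prove a corresponding Dvoretzky–Kiefer–Wolfowitz inequality. In the plane we find the exact constant, show that the rate is minimax, and prove a pointwise central limit theorem. We also obtain the sharp modulus of uniform stability under $W_\infty$ perturbations of both marginals. The method adapts Qiao's vertical-variation approach to density ridges.

## 1. Introduction

Let $d\ge2$, and let $\Omega,\Omega'\subset\mathbb R^d$ be bounded open convex sets with $C^2$ boundaries. Let $P,Q$ be probability measures on them, with densities $p,q$ that are positive and Hölder continuous on the closures.

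Let $T=\nabla\varphi_0$ be the Brenier map from $P$ to $Q$. By [Ca] and [CLW, Theorem 1.1], $T:\overline\Omega\to\overline{\Omega'}$ is a $C^{1,\alpha}$ diffeomorphism for some $\alpha\in(0,1)$, and $H=DT$ is symmetric positive definite. We take $\alpha$ small enough that $p,q\in C^\alpha$, and write $S=T^{-1}$. Constants $c,C>0$ may depend on $P,Q$.

Let $Q_n$ be the empirical measure of an i.i.d. sample $Y_1,\dots,Y_n$ from $Q$, and let $T_n$ be the Brenier map from $P$ to $Q_n$. This is the empirical multivariate quantile function of [CGHH]. The problem is to find the size of
$$\|T_n-T\|_\infty=\operatorname*{ess\,sup}_\Omega|T_n-T|.$$

### Previous results

- Local uniform consistency is proved in [CGHH, Se].
- Ghosal and Sen [GS, Theorem 5.4] obtained, on interior balls, the rate $r_{d,n}^{1/(d+2)}$, where $r_{d,n}$ bounds the squared $L^2$ risk. They suggested that it could be improved. Even with the sharp $L^2$ rates of [M1], this gives only $n^{-2/(d(d+2))}$, up to a logarithm when $d=2$. I know of no better uniform rate for general $P,Q$.
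- For the uniform measure on the flat torus, Goldman, Huesmann and Otto [GHO1, GHO2] proved much finer local estimates, which lead to uniform bounds of order $n^{-1/d}$ up to logarithms. Goldman and Huesmann [GH] proved Gaussian fluctuations of the displacement in that setting. See [AGT] for an earlier $L^2$ approximation.
- Manole, Balakrishnan, Niles-Weed and Wasserman [M2] proved a pointwise central limit theorem for a *smoothed* estimator on the torus. They assume $d\ge3$ and densities of smoothness greater than two. They leave $d=2$ open, except for uniform measures.
- González-Sanz, Mordant and Sheng [GMS] proved rates and a limit theorem for the empirical *potential* in integral norms.
- For deterministic perturbations that may be atomic, $L^2$ stability bounds appear in [LN, M1].

### New results

Put
$$a_n=\begin{cases}\log n/\sqrt n,&d=2,\\ (\log n/n)^{1/d},&d\ge3,\end{cases}\qquad h(t)=\begin{cases}t^2/\log(1/t),&d=2,\\ t^d,&d\ge3.\end{cases}$$

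**Theorem 1.** For all $n$ and $0<t\le1/2$,
$$\mathbb P(\|T_n-T\|_\infty>t)\le Ct^{-d}e^{-cnh(t)}.$$
Moreover, $ca_n\le\|T_n-T\|_\infty\le Ca_n$ with probability tending to one, and $\mathbb E\|T_n-T\|_\infty\asymp a_n$.

For $d=3$, for example, the exponent of $n$ improves from $-2/15$ to $-1/3$, and the logarithm is exact. For $d=2$, define
$$\Sigma(x)=\frac{\sqrt{\det H(x)}}{4\pi p(x)}\,H(x).$$

**Theorem 2.** Let $d=2$.

(a) For every continuous $2\times2$ matrix field $W$ on $\overline\Omega$,
$$\frac{\sqrt n}{\log n}\|W(T_n-T)\|_\infty\longrightarrow\max_{\overline\Omega}\|W\Sigma^{1/2}\|_{\rm op}\quad\text{in probability}.$$

(b) Let $\mathcal Q$ be any $C^\alpha$ neighbourhood of $q$ among probability densities on $\Omega'$. Write $T_{Q'}$ for the Brenier map from $P$ to $Q'$. For large $n$, every estimator $\widehat T$ satisfies
$$\sup_{Q'\in\mathcal Q}\mathbb P_{Q'}\big(\|\widehat T-T_{Q'}\|_\infty\ge ca_n\big)\ge1/2.$$

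If $P=Q$ is uniform on a domain of area one, the largest displacement is therefore asymptotic to $\log n/\sqrt{4\pi n}$.

Part (a) also gives a simultaneous confidence band. Estimate $H(x)$ by the symmetrized slope of the least-squares affine fit to $T_n$ on $\Omega\cap B(x,n^{-1/4})$. By Theorem 1 this estimate is uniformly consistent, and hence so is the resulting $\widehat\Sigma$. The band $|\widehat\Sigma(x)^{-1/2}(y-T_n(x))|\le Ka_n$ thus has limiting coverage one if $K>1$ and zero if $K<1$.

**Theorem 3.** Let $d=2$ and $x_0\in\Omega$. Let $T_n(x_0)$ be any measurable choice of subgradient of the empirical potential at $x_0$. Then
$$\sqrt{2n/\log n}\,\big(T_n(x_0)-T(x_0)\big)\Rightarrow N(0,\Sigma(x_0)).$$

**Theorem 4.** Let $\mu,\nu$ be any probability measures on $\overline\Omega,\overline{\Omega'}$ with $W_\infty(\mu,P),W_\infty(\nu,Q)\le\varepsilon\le1/2$. Every quadratic optimal coupling $\pi$ of $\mu,\nu$ satisfies
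$$\sup_{(z,y)\in\operatorname{spt}\pi}|y-Tz|\le C\varepsilon\log(1/\varepsilon).$$
For every $P,Q$ this order is attained as $\varepsilon\to0$, even with $\mu=P$.

With the $W_\infty$ rates of [GTS], Theorem 4 covers the optimal matching of two $n$-samples. Its uniform error is $O_{\mathbb P}(a_n\log n)$ for $d\ge3$ and $O_{\mathbb P}(n^{-1/2}\log^{7/4}n)$ for $d=2$. I do not claim that these two-sample logarithms are sharp.

### Method

Qiao [Q] studies a manifold defined by equations. He replaces the *horizontal* distance between the estimated and true manifolds by a *vertical* quantity: the estimated equations, evaluated on the true manifold. He treats its maximal norm as the supremum of an empirical process indexed by the manifold times a sphere.

We apply this idea to the graph of $T$. Its defining equation is $S_\#Q-P=0$, and the vertical residual $S_\#Q_n-P$ is exactly a centred empirical measure. The difficulty is to return to horizontal distance, because $T_n$ is piecewise constant and no implicit function theorem applies. We blow up at the scale of the unknown error and use a Liouville theorem.

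The blow-up follows the compactness method of [AL] and the large-scale viewpoint of [GHO1]. Linearization in random matching goes back to [CLPS, AST]. Testing against the linearized Neumann problem is used in [GMS], and coefficient freezing in [M2].

## 2. The error is almost constant on its own scale

Let $\pi$ be an optimal coupling of probability measures $\mu,\nu$ on $\overline\Omega,\overline{\Omega'}$. Rockafellar's construction gives a convex function $\varphi$ on $\mathbb R^d$, with all subgradients in $\overline{\Omega'}$, such that $\pi$ is supported on
$$G=\{(z,y)\in\overline\Omega\times\overline{\Omega'}:\ \varphi(w)\ge\varphi(z)+y\cdot(w-z)\ \text{for all }w\in\overline\Omega\}.$$
This set is compact and cyclically monotone. Put
$$\Delta=\max_{(z,y)\in G}|y-Tz|\ \ge\ \|\nabla\varphi-T\|_\infty.$$
Our upper bounds are proved for $\Delta$. Since $S$ is Lipschitz, they also bound the error of the inverse map, that is, of empirical multivariate ranks.

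Call $(\mu,\nu)$ **$(\delta,\kappa)$-balanced** if
$$|\mu(I)-P(I)|+|\nu(I)-Q(I)|\le\kappa|I|$$
for every half-open cube $I$ of the grid $\kappa\delta\mathbb Z^d$.

We use the Jörgens–Calabi–Pogorelov theorem: a convex Alexandrov solution of $\det D^2\Phi=1$ on $\mathbb R^d$ is a quadratic polynomial [Fi, Chapter 4].

**Lemma 5.** Let $U$ be $\mathbb R^d$ or a closed half-space. Let $H_0$ be symmetric positive definite, and let $m=\lambda\,\mathrm{Leb}|_U$ with $\lambda>0$. Let $\pi_j$ be finite measures supported on closed cyclically monotone sets $G_j$. Assume:

1. The marginals of $\pi_j$ converge vaguely to $m$ and $(H_0)_\#m$.
2. There is $C_0$ such that, for each $R$ and all large $j$, $|y-H_0z|\le C_0$ whenever $(z,y)\in G_j$ and $\min(|z|,|y|)\le R$.
3. All limit points of sequences $(z_j,y_j)\in G_j$ lie in $U\times H_0U$.

Then, for each $R$, the diameter of $\{y-H_0z:(z,y)\in G_j,\ |z|\le R\}$ tends to zero.

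*Proof.* The substitution $(H_0^{1/2}z,H_0^{-1/2}y)$ reduces to the case where $H_0$ is the identity. It suffices to argue along a subsequence on which $\pi_j$ has a vague limit $\pi_\infty$. By (1) and (2), both marginals of $\pi_\infty$ equal $m$. Its support is cyclically monotone and has bounded displacement. Every limit point $(z,y)$ as in (3) satisfies
$$(z-z')\cdot(y-y')\ge0\quad\text{for all }(z',y')\in\operatorname{spt}\pi_\infty.\tag{2.1}$$

If $U$ is a half-space, translate both variables so that $0\in\partial U$, and let $\mathsf R$ be the reflection in $\partial U$. Add to $\pi_\infty$ its image under $(z,y)\mapsto(\mathsf Rz,\mathsf Ry)$. For $z,y\in U$ we have $z\cdot\mathsf Ry\le z\cdot y=\mathsf Rz\cdot\mathsf Ry$. Hence cyclical monotonicity and (2.1) persist. We may thus assume that both marginals are $\lambda\,\mathrm{Leb}$ on $\mathbb R^d$.

The support now lies in the subdifferential of a finite convex function $\Phi$. Almost every $y$ is a subgradient at no more than one point. Thus, for Borel $E$,
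$$\lambda|\partial\Phi(E)|=\pi_\infty(\mathbb R^d\times\partial\Phi(E))=\pi_\infty(E\times\mathbb R^d)=\lambda|E|.$$
So $\Phi$ is quadratic, and bounded displacement forces $\nabla\Phi(z)=z+v$ for a fixed $v$. Taking $z'=(z+y-v)/2$ in (2.1) shows that every limit point has $y-z=v$. ∎

**Lemma 6.** (a) If $\mu\to P$ and $\nu\to Q$ weakly, then $\Delta\to0$.

(b) Given $M,\eta>0$, the following holds for all sufficiently small $\kappa$. If $\Delta\le\delta\le\kappa$ and $(\mu,\nu)$ is $(\delta,\kappa)$-balanced, then
$$|(y-Tz)-(y'-Tz')|\le\eta\delta$$
for all $(z,y),(z',y')\in G$ with $|z-z'|\le M\delta$.

*Proof.* (a) By stability and uniqueness of optimal couplings, $\pi\to(\mathrm{id},T)_\#P$. A limit $(z,y)$ of points of $G$ therefore satisfies $(z-w)\cdot(y-Tw)\ge0$ for all $w\in\overline\Omega$. Take $w=(z+Sy)/2$. Strict monotonicity of $T$ gives $z=Sy$.

(b) Suppose there are counterexamples with $\kappa_j\to0$, at points $z_j\to z_*$. Rescale by
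$$(z,y)\mapsto\big((z-z_j)/\delta_j,\ (y-Tz_j)/\delta_j\big),$$
and multiply masses by $\delta_j^{-d}$. Along a subsequence, the rescaled source domains converge to a set $U$ that is $\mathbb R^d$ or a half-space. The rescaled $T$ and $S$ converge locally uniformly to $H_0=H(z_*)$ and $H_0^{-1}$. This gives (3) of Lemma 5.

Balance gives (1), with $\lambda=p(z_*)$. The bound $\Delta\le\delta_j$ gives (2), with $C_0=2$. Lemma 5 now yields a contradiction. ∎

## 3. The vertical field

Put $A=pH^{-1}$, $b(x)=\operatorname{dist}(x,\partial\Omega)$ and $\Omega_r=\{x\in\Omega:b(x)\ge2r\}$. Fix a smooth probability density $k$ supported in the unit ball, and put $k_{x,r}=r^{-d}k((\cdot-x)/r)$.

For $x\in\Omega_r$ and a unit vector $e$, let $\psi=\psi_{x,r,e}$ solve
$$\int_\Omega A\nabla\psi\cdot\nabla v=\int k_{x,r}\,e\cdot\nabla v\quad(v\in H^1(\Omega)),\qquad\int\psi\,dP=0.\tag{3.1}$$
The solution is linear in $e$. Define the **vertical field** $Z_r$ and the local mean error $D_r$ by
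$$e\cdot Z_r(x)=\int\psi_{x,r,e}\,d(S_\#\nu-\mu),\qquad D_r(x)=\int k_{x,r}(\nabla\varphi-T).$$
Throughout, $\rho(z)=r+|z-x|$.

**Lemma 7.** On $\overline\Omega$ we have $|\psi|\le C\rho^{1-d}$ and $|\nabla\psi|\le C\rho^{-d}$. Moreover,
$$|\nabla\psi(z)-\nabla\psi(z')|\le C|z-z'|^\alpha\rho(z)^{-d-\alpha}\quad\text{if }|z-z'|\le r.$$

*Proof.* We use the Schauder estimate for the conormal problem [Li, Chapter 5]. Write $O_R=\Omega\cap B(z,R)$. If $\int_\Omega(A\nabla w-F)\cdot\nabla v=0$ for all $v\in C_c^\infty(B(z,2R))$, then
$$\|\nabla w\|_{\infty,O_R}+R^\alpha[\nabla w]_{\alpha,O_R}\le C\big(R^{-d/2}\|\nabla w\|_{2,O_{2R}}+\|F\|_{\infty,O_{2R}}+R^\alpha[F]_{\alpha,O_{2R}}\big).$$
Take $R=\rho(z)/16$. Both gradient bounds follow once we know that
$$\|\nabla\psi\|_{2,O_{2R}}\le CR^{-d/2}.\tag{3.2}$$

If $|z-x|\le3r$, then (3.2) is the energy estimate for (3.1). Otherwise $O_{2R}$ is disjoint from $B(x,\frac23|z-x|)\supset B(x,2r)$. Given $F\in L^2$ supported in $O_{2R}$, solve (3.1) with $F$ in place of $k_{x,r}e$, and call the solution $w$. The Schauder estimate at $x$ and the energy estimate give
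$$\Big|\int F\cdot\nabla\psi\Big|=\Big|\int k_{x,r}e\cdot\nabla w\Big|\le CR^{-d/2}\|F\|_2.$$
This proves (3.2).

To bound $\psi$, let $E_z$ be the set of $w\in\Omega$ such that $w-z$ makes an angle at least $\theta_0$ with $x-z$. Since $d\ge2$, a small fixed $\theta_0$ ensures $P(E_z)>1/2$ for all $z\ne x$. At distance $t$ from $z$ on the segment $[z,w]$ we have $\rho\ge c(\rho(z)+t)$. Hence $|\psi(z)-\psi(w)|\le C\rho(z)^{1-d}$.

Any two sets $E_z,E_{z'}$ intersect, so
$$|\psi(z)-\psi(z')|\le C\big(\rho(z)^{1-d}+\rho(z')^{1-d}\big).$$
Integrate over $z'$ with respect to $P$. ∎

Write $\varepsilon_0=W_\infty(\mu,P)$. It vanishes in Theorems 1–3.

**Lemma 8.** There is $C_1\ge1$ such that, if $\max(\Delta,\varepsilon_0)\le\delta$, $C_1\delta\le r\le1/2$ and $x\in\Omega_r$, then
$$|Z_r(x)-D_r(x)|\le C\delta(\delta/r)^\alpha+C\varepsilon_0\log(1/r).$$

*Proof.* Take $C_1\ge\operatorname{Lip}S$ and put $\xi=H^{-1}\nabla\psi$. For $(z,y)\in G$, Lemma 7 and Taylor's formula give
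$$\psi(Sy)-\psi(z)=\xi(z)\cdot(y-Tz)+O(\delta^{1+\alpha}\rho(z)^{-d-\alpha}).$$
Since $\varepsilon_0\le r$, we have $\int\rho^{-d-\alpha}d\mu\le Cr^{-\alpha}$. Thus
$$e\cdot Z_r(x)=\int\xi(z)\cdot(y-Tz)\,d\pi+O(\delta^{1+\alpha}r^{-\alpha}).$$
On the other hand, (3.1) with $v=\varphi-\varphi_0$ gives
$$e\cdot D_r(x)=\int\xi\cdot(\nabla\varphi-T)\,dP.$$
If $\mu=P$, the two integrals coincide and we are done.

In general, couple $(z,y)\sim\pi$ with $z'\sim P$ so that $|z-z'|\le\varepsilon_0$. The two integrands differ by at most
$$C\delta^{1+\alpha}\rho(z')^{-d-\alpha}+C\rho(z')^{-d}\big(\varepsilon_0+|y-\nabla\varphi(z')|\big).$$
Only the term containing $|y-\nabla\varphi(z')|$ needs attention. On the layer $\{b(z')\le4\varepsilon_0\}$ this quantity is at most $C\delta$, and the integral of $\rho^{-d}$ over the layer is at most $C\varepsilon_0/r$. So the layer contributes $O(\varepsilon_0)$.

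Let $\Lambda$ be the distributional Laplacian of $\varphi$ in $\Omega$, a positive measure. Outside the layer,
$$|y-\nabla\varphi(z')|\le C\inf_{v\in\mathbb R^d}\varepsilon_0^{-d}\int_{B(z',4\varepsilon_0)}|\nabla\varphi-v|\le C\varepsilon_0^{1-d}\Lambda(B(z',4\varepsilon_0)).$$
The first inequality is the interior gradient bound for convex functions. The second is the $BV$ Poincaré inequality, together with $|D^2\varphi|\le C\Lambda$. By Fubini's theorem, the remaining contribution is at most $C\varepsilon_0\int\rho^{-d}d\Lambda$.

For $R\ge r$ we have $|\nabla\varphi-Tx|\le CR$ on the convex set $\Omega\cap B(x,R)$, whose perimeter is at most $CR^{d-1}$. The divergence theorem gives $\Lambda(B(x,R))\le CR^d$. Hence $\int\rho^{-d}d\Lambda\le C\log(1/r)$. ∎

**Proposition 9 (vertical variation controls horizontal variation).** For every $\eta>0$ there is $M\ge1$ such that the following holds for all sufficiently small $\kappa$. Suppose that $\max(\Delta,\varepsilon_0)\le\delta\le\kappa$ and that $(\mu,\nu)$ is $(\delta,\kappa)$-balanced. Put $r=M\delta$. Then
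$$|y-Tz-Z_r(x)|\le\eta\delta+C\varepsilon_0\log(1/\delta)$$
for all $(z,y)\in G$ and $x\in\Omega_r$ with $|z-x|\le3r$.

*Proof.* Choose $M\ge C_1$ so that the first term in Lemma 8 is at most $\eta\delta/2$. Lemma 6(b), with parameters $4M$ and $\eta/2$, gives $|y-Tz-D_r(x)|\le\eta\delta/2$. ∎

Let $\mathcal N_r$ be a maximal $r$-separated subset of $\Omega_r$. It has at most $Cr^{-d}$ points. For small $r$, the interior ball condition puts every point of $\overline\Omega$ within $3r$ of $\mathcal N_r$. So Proposition 9 controls the error up to the boundary.

## 4. Proofs of Theorems 1 and 4

**Proof of Theorem 1.** Take $(\mu,\nu)=(P,Q_n)$. The points $X_i=SY_i$ are i.i.d. with law $P$, and
$$e\cdot Z_r(x)=\frac1n\sum_i\psi_{x,r,e}(X_i).$$
The summands are centred. By Lemma 7 they are bounded by $Cr^{1-d}$, and their variance is at most $Cr^{2-d}$ for $d\ge3$ and $C\log(1/r)$ for $d=2$.

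Fix $M,\kappa$ from Proposition 9 with $\eta=1/4$. Suppose that $\delta/2<\Delta\le\delta\le\kappa$. Then either balance fails, or $|Z_{M\delta}(x)|\ge\delta/4$ for some $x\in\mathcal N_{M\delta}$. Apply Bernstein's inequality to each of the $O(\delta^{-d})$ cubes and net points. This gives
$$\mathbb P(\delta/2<\Delta\le\delta)\le C\delta^{-d}e^{-cnh(\delta)}.$$

By Lemma 6(a), there is a fixed $\kappa'$ such that $(1,\kappa')$-balance implies $\Delta\le\kappa/2$. Hoeffding's inequality then gives $\mathbb P(\Delta>\kappa/2)\le Ce^{-cn}$. Summing over $\delta=2^jt\le\kappa$, $j\ge1$, proves the tail bound. Taking $t=Ka_n$ with $K$ large gives the upper bounds in probability and in expectation, since $\Delta$ is bounded.

For the lower bound with $d\ge3$, choose order $n/\log n$ disjoint balls in $\Omega'$ of radius $ca_n$, each with $Q$-mass at most $(\log n)/(2n)$. Each contains no sample point with probability at least $n^{-1/2-o(1)}$. These events are pairwise negatively correlated. By Chebyshev's inequality, some ball is empty with probability tending to one. Considering points near the preimage of its centre under $T$ gives $\|T_n-T\|_\infty\ge ca_n$.

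For $d=2$, the lower bound follows from Theorem 2(a), whose proof uses only the upper bound. ∎

**Proof of Theorem 4.** Keep the same $M,\kappa$. We may assume that $\varepsilon$ is small, so that $\Delta\le\kappa$, and that $\Delta\ge\varepsilon\log(1/\varepsilon)$. Take $\delta=\Delta$ and $r=M\delta$.

The discrepancy of each grid cube is at most $C\varepsilon(\kappa\delta)^{d-1}$, so balance holds for small $\varepsilon$. Lemma 7 gives
$$|Z_r|\le C\varepsilon\int_\Omega\rho^{-d}\le C\varepsilon\log(1/\varepsilon).$$
Proposition 9 now gives $\Delta\le\Delta/4+C\varepsilon\log(1/\varepsilon)$, as required.

For sharpness, fix $x\in\Omega$ and $e$, and take $r=\sqrt\varepsilon$. For small $R\ge r$, test (3.1) with $v(z)=\zeta((z-x)/R)\,e\cdot(z-x)$, where the cutoff $\zeta$ equals one on $B(0,1)$ and is supported in $B(0,2)$. This gives
$$1=\int A(x)\nabla\psi\cdot\nabla v+O(R^\alpha).$$
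The function $\operatorname{div}(A(x)\nabla v)$ is $O(1/R)$ and is supported in the annulus $R\le|z-x|\le2R$. Integration by parts and Poincaré's inequality show that the integral of $|\nabla\psi|$ over this annulus is at least $c$. Summing over dyadic $R$,
$$\int_{B(x,b(x)/2)}|\nabla\psi|\ge c\log(1/r).$$

Let $w=\nabla\psi/|\nabla\psi|$ on this ball wherever $\nabla\psi\neq0$, and let $w=0$ elsewhere. Take $\mu=P$ and $\nu=(T\circ(\mathrm{id}+c\varepsilon w))_\#P$, with $c$ small. Then $W_\infty(\nu,Q)\le\varepsilon$, and Lemma 7 gives $e\cdot Z_r(x)\ge c'\varepsilon\log(1/\varepsilon)$. By Lemma 8 and the upper bound just proved, $D_r(x)=Z_r(x)+o(\varepsilon)$. Since $|D_r(x)|\le\|\nabla\varphi-T\|_\infty$, the order is attained. ∎

## 5. Variances in the plane

From now on $d=2$. Fix a unit vector $e$, omit it from the notation, and put $\sigma(x)^2=e\cdot\Sigma(x)e$. For $x\in\Omega$, let $A_0=A(x)$ and
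$$\Gamma_x(w)=\frac{e\cdot A_0^{-1}w}{2\pi\sqrt{\det A_0}\;w\cdot A_0^{-1}w},\qquad\gamma_{x,r}(z)=\Gamma_x(z-x)\mathbf 1_{\{|z-x|>r\}}.$$
Differentiating the fundamental solution shows that $\int A_0\nabla\Gamma_x\cdot\nabla v=e\cdot\nabla v(0)$ in the sense of distributions. Homogeneity and the substitution $w=A_0^{1/2}w'$ give
$$p(x)\int_{r<|w|<s}\Gamma_x^2=\frac{p(x)\,e\cdot A_0^{-1}e}{4\pi\sqrt{\det A_0}}\log\frac sr=\sigma(x)^2\log\frac sr.\tag{5.1}$$

Let $\bar x$ be a boundary point nearest to $x$, and let $V\supset\Omega$ be the tangent half-plane there. Let $\mathsf R$ be the affine reflection in $\partial V$ that is orthogonal for the inner product defined by $A_0^{-1}$. Put
$$g_{x,r}=\gamma_{x,r}+\gamma_{x,r}\circ\mathsf R.$$

**Lemma 10.** If $x,x'\in\Omega_r$ and $|x-x'|\le r$, then $\|\psi_{x',r}-g_{x,r}\|_{L^2(\Omega)}\le C$.

*Proof.* Let $\chi_0=\Gamma_x*k_{x',r}$ and $\chi=\chi_0+\chi_0\circ\mathsf R$. On $V$ we have $|\mathsf Rz-x|\ge c|z-x|$, and therefore
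$$|\chi-g_{x,r}|\le Cr\rho^{-2},\qquad|\nabla\chi|\le C\rho^{-2}.$$
So it suffices to bound $u=\psi_{x',r}-\chi$ in $L^2(\Omega)$.

By reflection, $\int_VA_0\nabla\chi\cdot\nabla v=\int k_{x',r}e\cdot\nabla v$ for compactly supported Lipschitz $v$. Hence
$$\int_\Omega A\nabla u\cdot\nabla v=\int_\Omega(A_0-A)\nabla\chi\cdot\nabla v+\int_{V\setminus\Omega}A_0\nabla\chi\cdot\nabla v.$$

Fix $1<\beta<\min(3/2,\,2/(2-\alpha))$, with conjugate exponent $\beta'$. The field $(A_0-A)\nabla\chi$ is $O(|z-x|^{\alpha-2})$, so it is bounded in $L^\beta(\Omega)$.

On $V\setminus\Omega$ we have $|z-\bar x|\le2|z-x|$, so $|\nabla\chi|\le C|z-\bar x|^{-2}$. By the interior ball condition, $(V\setminus\Omega)\cap B(\bar x,t)$ has area at most $C\min(t^3,t^2)$. So $\nabla\chi$ is bounded in $L^\beta(V\setminus\Omega)$. By Sobolev extension and density,
$$\Big|\int_\Omega A\nabla u\cdot\nabla v\Big|\le C\|\nabla v\|_{L^{\beta'}(\Omega)}\quad\text{for }v\in W^{1,\beta'}(\Omega).\tag{5.2}$$

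Let $f$ be $u$ minus its mean over $\Omega$, and let $v$ solve $\int A\nabla v\cdot\nabla w=\int fw$ for all $w\in H^1(\Omega)$. Take $w=\psi_{z,t,e'}$ and let $t\to0$. Lemma 7 gives, for almost every $z$,
$$|\nabla v(z)|\le C\int_\Omega|z-z'|^{-1}|f(z')|\,dz'.$$
By Young's inequality, $\|\nabla v\|_{\beta'}\le C\|f\|_2$. Thus (5.2) gives $\|f\|_2^2\le C\|f\|_2$. Finally, the mean of $u$ is bounded because $|u|\le C/\rho$. ∎

Write $\|\cdot\|_P$ for the $L^2(P)$ norm and $L=\log(1/r)$.

**Lemma 11.** The following estimates hold uniformly as $r\to0$.

(a) If $r\le s$, $x,x'\in\Omega_s$ and $|x-x'|\le s$, then
$$\|\psi_{x',s}\|_P^2\le2\sigma(x')^2\log(1/s)+O(\sqrt L),$$
$$\|2\psi_{x,r}-\psi_{x',s}\|_P^2\le2\sigma(x)^2\log(s/r^2)+O(\sqrt L).$$

(b) If $x,x'$ lie in a fixed compact subset of $\Omega$ and $|x-x'|\ge r$, then
$$\|\psi_{x,r}\|_P^2=\sigma(x)^2L+O(\sqrt L),$$
$$\|\psi_{x,r}-\psi_{x',r}\|_P^2=\big(\sigma(x)^2+\sigma(x')^2\big)\log\frac{|x-x'|}r+O(\sqrt L).$$

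*Proof.* All the norms are $O(\sqrt L)$. By Lemma 10, replacing each $\psi$ by the corresponding $g$ changes their squares by $O(\sqrt L)$. For an integrand of size $O(|z-x|^{-2})$, replacing $p(z)$ by $p(x)$ costs $O(1)$.

(a) The sets $\Omega$ and $\mathsf R\Omega$ are disjoint, and $\mathsf R$ preserves area. Hence
$$\int_\Omega g_{x,s}^2\le2\int_{s<|w|<C}\Gamma_x^2.$$
Applying this at $x'$ and using (5.1) gives the first bound.

For $z\in\Omega$ we have $|\mathsf Rz-x|\ge2s$. So $2g_{x,r}-g_{x,s}$ equals $2\gamma_{x,r}+O(1/s)$ on $B(x,s)$ and equals $g_{x,s}$ elsewhere. The second bound follows because $4\log(s/r)+2\log(1/s)=2\log(s/r^2)$.

(b) The reflected terms are bounded, so the first formula is (5.1). Put $t=|x-x'|$. Outside $B(x,3t)$,
$$|\gamma_{x,r}-\gamma_{x',r}|\le C\big(t|z-x|^{-2}+t^\alpha|z-x|^{-1}\big),$$
and the right side has bounded $L^2$ norm there. Inside $B(x,3t)$, up to $O(1/t)$, the difference equals $\gamma_{x,r}$ on $B(x,t/2)$, equals $-\gamma_{x',r}$ on $B(x',t/2)$, and vanishes elsewhere. Apply (5.1). ∎

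## 6. Proof of Theorem 2

For $P$-centred $f$, write $\mathbb G_nf=n^{-1/2}\sum_if(X_i)$. Fix $K$ so that $\Delta\le\delta:=Ka_n$ with probability tending to one.

**Upper bound in (a).** Fix $\eta>0$, and take $M,\kappa$ and $r=M\delta$ from Proposition 9. Balance holds with probability tending to one, and $L\sim\frac12\log n$. If $|f|\le C/r$ and $0<u=O(L)$, Bernstein's inequality gives
$$\mathbb G_nf\le\sqrt{2u}\,\|f\|_P+O(1)\tag{6.1}$$
outside an event of probability $e^{-u}$.

The variance can double near the boundary, so a direct union bound would lose the constant. We use two stages. For $s=2^jr$, $j\ge0$, consider the layer $\{2s\le b<4s\}$. It contains at most $Cs/r^2$ points of $\mathcal N_r$, and it contains an $s$-net of itself with at most $C/s$ points. Assign to each $x\in\mathcal N_r$ in the layer a point $x'$ of this net with $|x-x'|\le s$.

Apply (6.1) to each $\psi_{x',s}$ with $u=\log(1/s)+\sqrt L$, and to each $2\psi_{x,r}-\psi_{x',s}$ with $u=\log(s/r^2)+\sqrt L$. There are $O(L)$ nonempty layers, so the total failure probability is $O(Le^{-\sqrt L})$. Outside this event, Lemma 11(a) gives
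$$\mathbb G_n\psi_{x',s}\le2\sigma(x')\log(1/s)+O(L^{3/4}),$$
$$\mathbb G_n(2\psi_{x,r}-\psi_{x',s})\le2\sigma(x)\log(s/r^2)+O(L^{3/4}).$$
Add these inequalities and use $|\sigma(x)-\sigma(x')|\le Cs^\alpha$. We obtain
$$\mathbb G_n\psi_{x,r}\le2\sigma(x)L+O(L^{3/4})\quad\text{for all }x\in\mathcal N_r.$$

Since $\eta$ is arbitrary, Proposition 9 yields
$$\sup_{(z,y)\in G}\Big[a_n^{-1}e\cdot(y-Tz)-|\Sigma(z)^{1/2}e|\Big]\le o_{\mathbb P}(1).$$
As $\Delta/a_n\le K$, a finite net of the circle makes this uniform in $e$. The identity $|Wv|=\sup_{|e|=1}(W^\top e)\cdot v$ gives the upper bound.

**Lower bound in (a).** We use three published facts.

1. If $J$ centred functions have unit variance and are bounded by $B$, the joint law of their $\mathbb G_n$-values differs on rectangles from the matching Gaussian law by at most $C(B^2\log^7(nJ)/n)^{1/6}$ [CCK, Proposition 2.1].
2. If the increment variances of two centred Gaussian vectors of length $J$ differ by at most $\vartheta$, their expected maxima differ by at most $\sqrt{\vartheta\log J}$ [Ch].
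3. Let $I_N=[N/4,3N/4]^2\cap\mathbb Z^2$. Normalize the discrete Gaussian free field on $[0,N]^2$ so that its increment variances on $I_N$ are $2\log|i-j|+O(1)$. Its expected maximum over $I_N$ is $(2+o(1))\log N$. This is [BDG, Theorem 2] combined with Gaussian concentration.

Fix $x_*\in\Omega$ and $0<\tau<1/2$. Now take $r=n^{-\tau}$, $N=\lfloor1/(rL)\rfloor$, and $x_i=x_*+ri$ for $i\in I_N$. All these points tend to $x_*$, and $\log N\sim L$.

By Lemma 11(b), the Gaussian vector with the covariance of $(\mathbb G_n\psi_{x_i,r})_i$ has increment variances $2\sigma(x_*)^2\log|i-j|+o(L)$ for $i\ne j$. By facts 2 and 3, its expected maximum is $(2\sigma(x_*)+o(1))L$. The maximum has variance $O(L)$. Fact 1 applies after normalization, with $B=C/r$, and gives
$$L^{-1}\max_i\mathbb G_n\psi_{x_i,r}\to2\sigma(x_*)\quad\text{in probability}.$$

Lemma 8 gives $\max_i|Z_r(x_i)-D_r(x_i)|=o_{\mathbb P}(a_n)$. Thus, on every neighbourhood of $x_*$, the essential supremum of $e\cdot(T_n-T)$ is at least $(2\tau\sigma(x_*)-o_{\mathbb P}(1))a_n$. Let $\tau\uparrow1/2$. Since $x_*$ and $e$ are arbitrary and $W$ is continuous, the lower bound follows.

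**Part (b).** Take $r=n^{-1/8}$. Choose $J\asymp1/r$ points $x_j$ that are $\sqrt r$-separated and lie in a fixed closed ball in $\Omega$. Put $f_j=\psi_{x_j,r}$, and let $Q^j$ have density
$$q\,\big(1+\theta n^{-1/2}f_j\circ S\big),$$
where $\theta>0$ is a small constant. Since $\|f_j\|_{C^1}\le Cn^{1/4}$, these densities lie in $\mathcal Q$ for large $n$. Also,
$$\mathrm{KL}\big((Q^j)^{\otimes n}\,\|\,Q^{\otimes n}\big)\le\theta^2\|f_j\|_P^2\le C\theta^2\log J.$$

Consider the pair $(P,Q^j)$. For fixed $\kappa$ and large $n$, it is $(\delta',\kappa)$-balanced for every $\delta'$. By Cauchy–Schwarz, $|Z_s|\le Ca_n$ for $s\ge n^{-1/2}$. Lemma 6(a) and Proposition 9, applied at the scale $\max(\Delta,a_n)$ with $\eta=1/4$, give $\Delta\le Ca_n$. Lemma 8 then gives
$$\int k_{x_i,r}\,e\cdot(T_{Q^j}-T)=\theta n^{-1/2}\int f_if_j\,dP+o(a_n).$$
Compare $T_{Q^i}$ and $T_{Q^j}$ using these averages at $x_i$ and at $x_j$. For $i\ne j$, Lemma 11(b) yields
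$$2\|T_{Q^i}-T_{Q^j}\|_\infty\ge\theta n^{-1/2}\|f_i-f_j\|_P^2-o(a_n)\ge c\theta a_n.$$
For small $\theta$, Fano's inequality completes the proof. ∎

## 7. Proof of Theorem 3

Put $\ell=\log n$. Fix $K>1+1/\alpha$, and take $r=\ell^K/\sqrt n$. Since $\Delta=O_{\mathbb P}(a_n)$, Lemma 8 gives
$$D_r(x_0)=Z_r(x_0)+o_{\mathbb P}(n^{-1/2}).$$
We have $\|\psi_{x_0,r}\|_P^2\sim\sigma(x_0)^2\ell/2$ and $\|\psi_{x_0,r}\|_\infty=o(\sqrt{n\ell})$. The Lindeberg theorem and the Cramér–Wold device give
$$\sqrt{2n/\ell}\,D_r(x_0)\Rightarrow N(0,\Sigma(x_0)).$$
It remains to show that $y-Tz$ oscillates by $O_{\mathbb P}(\ell^{1/4}/\sqrt n)$ over the points $(z,y)\in G$ with $|z-x_0|\le r$.

**Rescaling.** Use the coordinates
$$\sqrt n\,H(x_0)^{1/2}(z-x_0),\qquad\sqrt n\,H(x_0)^{-1/2}(y-Tx_0),$$
and multiply masses by $n$. Keep the names $z,y,G$. Let $\Xi$ be the counting measure of the rescaled sample. Write $B_R$ for the closed ball of radius $R$ about $0$, and put
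$$\omega(R)=\operatorname{diam}\{y-z:(z,y)\in G,\ z\in B_R\}.$$
Let $R_0=\ell^{K'}$, where the constant $K'\ge2$ is chosen below. On $B_{3R_0}$, the rescaled $P$ and $Q$ both have density $\lambda+O(n^{-\alpha/3})$, where $\lambda=p(x_0)/\sqrt{\det H(x_0)}$.

Let $\zeta$ be a smooth cutoff equal to one on $B_{1/2}$ and supported in $B_{3/4}$. Let $\chi_s$ be the convolution of $k_{0,s}$ with $w\mapsto e\cdot w/(2\pi|w|^2)$. Consider the functions
$$f(z)=\zeta(z/R)\,[\chi_s(z-x)-\chi_s(z-x')].\tag{7.1}$$
With probability tending to one, the following three properties hold.

- **(E1)** $|y-z|\le C\ell$ whenever $(z,y)\in G$ and $z$ or $y$ lies in $B_{3R_0}$.
- **(E2)** Every grid square of side $\ell^{1/8}$ in $B_{3R_0}$ has $\Xi$-mass $\lambda\ell^{1/4}(1+O(\ell^{-1/16}))$.
- **(E3)** For all $1\le s\le R\le R_0$, all $x,x',v\in B_{R_0}$ and all unit $e$,
$$\Big|\int f(y-v)\,d\Xi(y)-\lambda\int f\Big|\le\ell^{1/8}.$$

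Property (E1) follows from the bound on $\Delta$, and (E2) from Bernstein's inequality. In (E3), the functions are uniformly bounded, are uniformly Lipschitz in their parameters, and have squared $L^2$ norm $O(\log\ell)$. Also $\Xi(B_{3R_0})\le\ell^{O(1)}$ with probability tending to one. So it suffices to check a net of $\ell^{O(1)}$ parameter values. At each, Bernstein's inequality gives failure probability at most $2e^{-c\ell^{1/8}}$.

**Decay of oscillation.** We claim that there is $\theta\in(0,1/8)$, independent of $K'$, such that, for large $n$ and on these events,
$$\omega(\theta R)\le\tfrac12\max(\omega(R),\ell^{1/4})\quad\text{for }\ell^2\le R\le R_0.\tag{7.2}$$

Put $\delta=\max(\omega(R),\ell^{1/4})$. By (E1), $\delta\le C\ell=o(R)$. Let $v$ be one of the displacements $y-z$ with $z\in B_R$. The rescaled transport map has the form $z+v+\nabla u(z)$, where $u(0)=0$ and $|\nabla u|\le\delta$ almost everywhere on $B_R$.

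Take $x,x'\in B_{\theta R}$ and $s=M\delta$ in (7.1), with $M\ge1$ fixed. By (E1), every point transported into the support of $f(\cdot-v)$ lies in $B_R$. Thus (E3) gives
$$\Big|\int_{B_R}[f(z+\nabla u(z))-f(z)]\,dz\Big|\le C\ell^{1/8}.$$
We have $|D^2f(z)|\le C(s+|z-x|)^{-3}+C(s+|z-x'|)^{-3}$. Taylor's formula therefore yields
$$\Big|\int\nabla f\cdot\nabla u\Big|\le C\delta/M+C\ell^{1/8}.$$

Next,
$$\operatorname{div}\nabla f=\operatorname{div}\big((k_{x,s}-k_{x',s})e\big)+E,$$
where $E$ comes from derivatives of the cutoff. It is supported in $\{R/2\le|z|\le R\}$. Since $|x-x'|\le2\theta R$, it satisfies $|E|\le C\theta R^{-3}$. Using $|u|\le\delta R$ on $B_R$ and taking the supremum over $e$, we obtain
$$\Big|\int(k_{x,s}-k_{x',s})\nabla u\Big|\le C(\theta+1/M)\delta+o(\delta).\tag{7.3}$$

To pass from averages to points, recentre $G$ at $(x,x+v)$, divide lengths by $\delta$, and divide masses by $\delta^2$. Along any sequence of such choices with $n\to\infty$, Lemma 5 applies with $U=\mathbb R^2$ and $H_0$ the identity. Its first hypothesis follows from (E2), since $\delta\ge\ell^{1/4}$. For the second, (E1) puts the relevant source points in $B_R$, where $|y-z-v|\le\delta$.

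Hence every displacement at $x$ equals $v+\int k_{x,s}\nabla u+o(\delta)$, uniformly over all choices. The same holds at $x'$. Choosing $\theta$ small and $M$ large in (7.3) proves (7.2).

**Iteration.** Take $K'=K+2+\log_2(1/\theta)$. Starting from $\omega(R_0)\le C\ell$, apply (7.2) a total of $\lceil\log_2\ell\rceil$ times. For large $n$ this gives
$$\omega(\theta\ell^{K+2})\le\ell^{1/4}.$$
The ball $B_{\theta\ell^{K+2}}$ contains the rescaled $B(x_0,r)$. This is the required oscillation bound. ∎
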